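\documentclass[final,1p,times]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\U}{\mathcal U}
\newcommand{\Le}{\leqslant}
\newcommand{\Ge}{\geqslant}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Res}{Res}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\begin{frontmatter}

\title{Factoring linear partial differential operators is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

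\begin{abstract}
Algorithms that factor linear ordinary differential operators with rational function coefficients go back to the nineteenth century. We show that no such algorithm exists for linear partial differential operators (LPDOs). Irreducibility of an LPDO is undecidable in three variables over the rational numbers, in four variables over the real or complex numbers, and in eight variables over every field of characteristic zero. The proof rests on a universality theorem: every projective variety, together with its rational points over all extension fields, is the set of factorizations of one LPDO in two variables. To obtain it, we prove an analogue of Bertini's theorem for left ideals of differential operators. In two variables over the rational numbers, we show that an irreducibility test would decide Hilbert's tenth problem over $\Q$, and that the existence of a right factor of order five is undecidable.
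\end{abstract}
\end{frontmatter}

\section{Introduction}

In this paper, we study the problem of factoring linear partial differential operators (LPDOs) with rational function coefficients. For a field $k$ of characteristic zero, these operators form the ring
$$
\D_m(k)=k(x_1,\ldots,x_m)[\partial_1,\ldots,\partial_m],\qquad \partial_i=\partial/\partial x_i.
$$
An LPDO is called reducible if it is a product of two operators of positive order.

We prove that no algorithm decides whether an operator with coefficients in $\Z[x_1,\ldots,x_m]$ is reducible in $\D_m(k)$. This holds for $k=\Q$ and $m\Ge3$, for $k$ algebraically closed or real closed and $m\Ge4$, and for every $k$ and $m\Ge8$ (see Theorem~\ref{main}). In particular, there is no factoring algorithm in these rings. Over $\mathbb C$, there is not even a computable bound for the degrees of the coefficients of a factor (see Corollary~\ref{nobound}).

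The reason is a phenomenon that already occurs in two variables. Given a projective variety $X$ over a field $F$ of characteristic zero, we construct an operator whose factorizations over $F'(x,t)$ are in bijection with $X(F')$ for every extension $F'$ of $F$ (see Theorem~\ref{universality}). Hence, an irreducibility test in $\D_2(\Q)$ would decide whether a polynomial equation has a rational solution (see Corollary~\ref{twovariables}).

For $m=1$ and $k=\overline\Q$, a factoring procedure was given by Beke \cite{Beke}, and efficient algorithms are now available \cite{vanHoeij}, \cite[Chapter~4]{vdPS}. For $m\Ge2$, the search for an algorithm is a long-standing problem; see \cite{Tsarev,Schwarz} for accounts of it. Algorithms are known for operators with squarefree symbol \cite{GS}, for systems with a finite-dimensional solution space \cite{LST}, and for factorizations with polynomial coefficients \cite{GHL}. In the last case, an operator has only finitely many factorizations \cite{BHL}. With rational coefficients, an example of Landau shows that even the number of irreducible factors is not determined. This led Cassidy and Singer \cite{CS} to decompose the group of solutions, which is a linear differential algebraic group, instead of the operator. Minchenko and Ovchinnikov \cite{MO} named algorithms for factoring LPDOs as one of the two goals of their work on such groups, and this was our starting point.

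The closest negative results known to us concern solutions rather than factors. The existence of power series, polynomial, and rational solutions of linear partial differential equations is undecidable \cite{DL,AP,Paramonov}. For $m\Ge2$, however, a solution does not give a factor. It is also known that every projective variety is a variety of subrepresentations of a fixed dimension vector in a quiver representation \cite{Reineke}. This does not bear on irreducibility, since those representations always have subrepresentations of other dimensions. The main difficulty for us is to rule out \emph{all} unwanted factors.

We do this in two steps. First, we consider a linear family of groups isogenous, in the sense of \cite{CS}, to the solution group of one fixed evolution equation. We show that a group from the family is defined by a single operator exactly when a certain symmetric matrix has rank one, and that a sum of several of them never is. The operators that arise are classical Darboux transforms \cite{MS}. This realizes $X$ as the set of common right factors of a left ideal. Second, we show that a general element of a left ideal has no other proper right factors (see Theorem~\ref{Bertini}). On the Diophantine side, we need undecidability for \emph{projective} varieties over rational function fields. We obtain it by adapting the arguments of Denef \cite{Denef} and of Kim and Roush \cite{KR,Eisentraeger}, and Pop's test for algebraic dependence by Pfister forms \cite{Pop}.

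Our operators involve only $\partial_1$ and $\partial_2$; the other variables enter through the coefficients. We do not settle the irreducibility problem in $\D_2(\overline\Q)$ or $\D_3(\overline\Q)$, nor the computability of the Cassidy--Singer decomposition.

The plan of the paper is the following. Section~\ref{basics} fixes the notation. In Section~\ref{varieties}, we prove the Bertini theorem and the universality theorem. Section~\ref{mainsection} contains the Diophantine preparation and the main result. In Section~\ref{prescribed}, we show that the existence of a factor of a prescribed order is undecidable with one variable fewer, in particular in $\D_2(\Q)$.

\section{Basic definitions}\label{basics}

All fields have characteristic zero. Let $\Delta=\{\partial_x,\partial_t\}$. A $\Delta$-field is a field $K$ on which $\partial_x$ and $\partial_t$ act as commuting derivations. We write $b_x$ and $b_t$ for the derivatives of $b\in K$. For a field $F$, we regard $F(x,t)$ as a $\Delta$-field with constants $F$. The ring of differential polynomials in $y=(y_1,\ldots,y_l)$ is denoted by $K\{y\}$, and its field of fractions by $K\langle y\rangle$.

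Let $K[\Delta]$ be the ring of differential operators over $K$. A nonzero $P\in K[\Delta]$ has an order $\ord P$ and a symbol $\sigma(P)\in K[\xi,\eta]$, which is a form of degree $\ord P$. We have $\sigma(PQ)=\sigma(P)\sigma(Q)$. For a left ideal $I$, the symbols of its nonzero elements span a homogeneous ideal $\gr I$.

\begin{definition}
An operator $B\in K[\Delta]$ is a \emph{proper right factor} of $L\in K[\Delta]$ if $L=AB$ for some $A\in K[\Delta]$, and both $A$ and $B$ have positive order. Two factors are \emph{equivalent} if one is obtained from the other by left multiplication by an element of $K^*$.
\end{definition}

Modules are left modules. The tensor product over $K$ of two $K[\Delta]$-modules is a $K[\Delta]$-module by the Leibniz rule. A finitely generated $K[\Delta]$-module has a characteristic variety, which is the support over $K[\xi,\eta]$ of the graded module of any good filtration. It can only decrease on passing to a submodule or a quotient. It is contained in the origin if and only if the module is finite-dimensional over $K$ \cite[Chapter~2]{Bjork}.

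We denote by $K((\partial_x^{-1}))$ the skew field of formal pseudo-differential operators
$$
T=\sum_{i\Le n}b_i\partial_x^i,\qquad b_i\in K.
$$
If $b_n\ne0$, then $n$ is the order of $T$ and $b_n$ is its leading coefficient. We set $T_t=\sum(b_i)_t\partial_x^i$. In formulas for such series, dots stand for terms of lower order.

Two effective tools will be used, both over $K=\Q(s_1,\ldots,s_e)(x,t)$. The first is Gr\"obner bases, which compute kernels of maps of finitely presented $K[\Delta]$-modules, the ideal $\gr I$, and the operators of bounded order in $I$ (see, for example, \cite{ChyzakSalvy}). The second is that the theory of differentially closed $\Delta$-fields has effective quantifier elimination \cite{Seidenberg,McGrail}. Every $\Delta$-field is contained in a differentially closed one.

\begin{lemma}\label{density}
Let $h\in F(x,t)\{y_1,\ldots,y_l\}$ be nonzero. Then $h(q)\ne0$ for some $q\in\Q[x,t]^l$.
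\end{lemma}
\begin{proof}
After clearing denominators, $h$ is a nonzero polynomial over $F$ in $x$, $t$, and finitely many derivatives of the $y_i$. Choose rational values of all these variables at which it does not vanish. Take for $q$ the Taylor polynomials with the chosen derivatives at the chosen point.
\end{proof}

\section{Varieties of right factors}\label{varieties}

Throughout this section, $F$ is a field and $K=F(x,t)$. We first pass from left ideals to single operators, and then construct the left ideals that we need.

\subsection{Differential Bertini's theorem}

\begin{theorem}\label{Bertini}
Let $I\subset K[\Delta]$ be a nonzero left ideal. There exists a nonzero $L\in I$ such that, for every $\Delta$-field $E\supset K$ and every $B\in E[\Delta]$ of positive order,
$$
B\ \text{is a proper right factor of}\ L\ \text{in}\ E[\Delta]\quad\Longleftrightarrow\quad I\subset E[\Delta]B.
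$$
If $F=\Q(s_1,\ldots,s_e)$, then $L$ can be computed from generators of $I$.
\end{theorem}
\begin{proof}
Write $\gr I=f\mathfrak a$, where the form $f$ is the greatest common divisor of $\gr I$. The homogeneous ideal $\mathfrak a\subset K[\xi,\eta]$ has no zeros on the projective line, so it contains all forms of large degree. Choose $\nu>\deg f$ such that $\mathfrak a$ contains all forms of degree $\nu-\deg f$ and $I$ is generated by operators of order less than $\nu$. Let $P_1,\ldots,P_l$ be a $K$-basis of the space of operators in $I$ of order at most $\nu$. For differential indeterminates $y_1,\ldots,y_l$, set
$$
L_y=y_1P_1+\cdots+y_lP_l.
$$
Then $\sigma(L_y)=f\sigma_0$, where $\sigma_0$ is a form of positive degree whose coefficients are algebraically independent over $K$. Hence, $\xi$ does not divide $\sigma_0$, and the roots of $\sigma_0(1,\eta)$ are simple and transcendental over $K$.

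Let $\U\supset K\langle y\rangle$ be differentially closed, and let
$$
L_y=AB,\qquad A,B\in\U[\Delta],\qquad\ord A>0.
$$
We will show that $I\subset\U[\Delta]B$ and then specialize $y$.

\medskip
\emph{Step 1: the forms $\sigma(B)$ and $\sigma_0$ are coprime.} Suppose that both vanish at $(1,\lambda)$. Since $\lambda$ is transcendental over $K$, it is a simple root of $\sigma(L_y)(1,\eta)$. Therefore,
\begin{equation}\label{nonvanishing}
\sigma(A)(1,\lambda)\ne0,\qquad\frac{\partial\sigma(B)}{\partial\eta}(1,\lambda)\ne0,\qquad\sigma(P_i)(1,\lambda)\ne0\quad(1\Le i\Le l).
\end{equation}
Let $M=\U((\partial_x^{-1}))$. Every $\rho=\lambda\partial_x+\cdots\in M$ makes $M$ a $\U[\Delta]$-module, in which $\U[\partial_x]$ acts by left multiplication and
$$
\partial_t\cdot T=T_t+T\rho.
$$
For a nonzero operator $P$, we have
\begin{equation}\label{leading}
P\cdot(b\partial_x^n+\cdots)=\sigma(P)(1,\lambda)\,b\,\partial_x^{n+\ord P}+\cdots.
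\end{equation}
In particular, $B\cdot1$ has order less than $\ord B$. Replace $\rho$ by $\rho+c\partial_x^{-i}$, where $c\in\U$ and $i\Ge0$. By induction on $j$, this changes $\partial_t^j\cdot1$ by $j\lambda^{j-1}c\,\partial_x^{j-1-i}+\cdots$. So, it changes $B\cdot1$ by
$$
\frac{\partial\sigma(B)}{\partial\eta}(1,\lambda)\,c\,\partial_x^{\ord B-1-i}+\cdots.
$$
By \eqref{nonvanishing}, the coefficients of $\rho$ can be chosen one after another so that $B\cdot1=0$. We fix this $\rho$.

Let $\Omega=\Omega_{\U/K}$ be the space of K\"ahler differentials. It is a $\U[\Delta]$-module in which $\Delta$ commutes with $d\colon\U\to\Omega$ \cite{Johnson}. Let $\theta$ run over the monomials in $\Delta$. Since the $\theta y_i$ are algebraically independent over $K$, the $\theta\,dy_i$ form a $\U$-basis of a submodule $\Phi\subset\Omega$. For $P=\sum p_\theta\theta$, set
$$
dP=\sum dp_\theta\otimes\theta\in\Omega\otimes\U[\Delta].
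$$
We have $d(\partial P)=\partial\cdot dP$ for $\partial\in\Delta$, and $d(bP)=b\,dP+db\otimes P$ for $b\in\U$. Thus, if $A=\sum a_\theta\theta$, then
$$
\sum_i dy_i\otimes P_i=dL_y=A\cdot dB+\sum_\theta da_\theta\otimes\theta B.
$$
Apply the homomorphism $P\mapsto P\cdot1$ to the second factor, and let $w\in\Omega\otimes M$ be the image of $dB$. Since $B\cdot1=0$, we obtain
\begin{equation}\label{variation}
A\cdot w=\sum_i dy_i\otimes(P_i\cdot1).
\end{equation}
The right-hand side is nonzero by \eqref{nonvanishing} and \eqref{leading}.

An element of $(\Omega/\Phi)\otimes M$ can be written as a series in $\partial_x^{-1}$ with coefficients in $\Omega/\Phi$, and \eqref{leading} remains true for such series. Hence, $A$ acts injectively on this module. Now \eqref{variation} implies that $w\in\Phi\otimes M$. Write
$$
w=\sum_{i,\theta}\theta\,dy_i\otimes w_{i,\theta},
$$
and let $n\Ge0$ be the largest order of a monomial $\theta$ for which some $w_{i,\theta}$ is nonzero. The terms with $\ord\theta=n$ form a nonzero element of the free $\U[\xi,\eta]$-module $\U[\xi,\eta]^l\otimes_\U M$. The terms of $A\cdot w$ with $\ord\theta=n+\ord A$ form the product of this element and $\sigma(A)$, which is again nonzero. But only $\theta=1$ occurs on the right-hand side of \eqref{variation}. This contradicts $\ord A>0$.

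\medskip
\emph{Step 2: $I\subset\U[\Delta]B$.} Let $N$ be the image of $\U[\Delta]I$ in $\U[\Delta]/\U[\Delta]B$. It is a quotient of $\U[\Delta]I/\U[\Delta]L_y$, whose graded module lies in $(f)/(f\sigma_0)$ and is annihilated by $\sigma_0$. So, both $\sigma_0$ and $\sigma(B)$ vanish on the characteristic variety of $N$. By Step~1, $N$ is finite-dimensional over $\U$. Its graded module for the induced filtration is then a finite-dimensional ideal of $\U[\xi,\eta]/(\sigma(B))$. In this ring, $\sigma_0$ is a non-zero-divisor of positive degree. Hence, $N=0$.

\medskip
\emph{Step 3: specialization.} Consider the following property of a tuple $q$ in a differentially closed field containing $K$: the operator $L_q=\sum q_iP_i$ has order $\nu$ and, whenever $L_q=AB$ with $\ord A>0$, all $P_i$ are left multiples of $B$. All operators involved have order at most $\nu$, so this is a first-order property with parameters in $K$. It is therefore equivalent to a quantifier-free formula. Let $h\in K\{y\}$ be the product of the nonzero differential polynomials that occur in this formula. By Step~2, the formula holds for $y$. Hence, it holds for every $q$ with $h(q)\ne0$. By Lemma~\ref{density}, there is such a $q\in\Q[x,t]^l$. Set $L=L_q$.

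Let $B$ be a proper right factor of $L$ in $E[\Delta]$. Then the $P_i$ are left multiples of $B$ over a differentially closed extension of $E$. The equation $P_i=QB$ is a system of linear algebraic equations for the coefficients of $Q$, so it is solvable over $E$. Thus, $I\subset E[\Delta]B$. Conversely, this inclusion implies that $L$ is a left multiple of $B$ and, by the choice of $\nu$, that $\ord B<\nu$.

Finally, $\nu$ and the $P_i$ are computed by Gr\"obner bases, $h$ by quantifier elimination, and $q$ by enumeration.
\end{proof}

\subsection{An operator without symmetries}

We fix the operator
$$
H=\partial_t-S,\qquad S=a\,\partial_x^4,\qquad a=x(x-1)(x-t).
$$
It has many polynomial solutions. Indeed, $S$ lowers the degree in $x$ on $\Q[x,t]$. So, if $J$ denotes integration in $t$ from $0$, then the sums
\begin{equation}\label{psi}
\psi_l=\sum_{i\Ge0}(JS)^i(x^l),\qquad l\Ge0,
\end{equation}
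are finite. The polynomial $\psi_l$ has degree $l$ in $x$, and $H(\psi_l)=0$.

Let $R=K[\partial_x]$ and $\widehat R=K((\partial_x^{-1}))$. The formula
$$
\nabla T=T_t-[S,T]
$$
defines a derivation of $\widehat R$ that preserves $R$. A direct calculation gives
\begin{equation}\label{nabla}
\nabla(b\partial_x^n+\cdots)=-(4ab_x-na_xb)\,\partial_x^{n+3}+\cdots.
\end{equation}

\begin{lemma}\label{constants}
If $T\in\widehat R$ and $\nabla T=0$, then $T\in F$.
\end{lemma}
\begin{proof}
Note first that, if $b\in K^*$ and $4ab_x=na_xb$, then $4$ divides $n$ and $b\in F(t)\,a^{n/4}$. Indeed, the residue of $b_x/b$ at $x=0$ is an integer, and it equals $n/4$.

Let $T\ne0$. By this observation and \eqref{nabla},
$$
T=fS^j+T',\qquad f\in F(t)^*,\quad j\in\Z,\quad\ord T'<4j.
$$
Since $f$ commutes with $S$, the series $\nabla T'=-(fS^j)_t$ has order at most $4j$. If $T'$ had order $4j-1$ or $4j-2$, then $\nabla T'$ would have order greater than $4j$, by the same observation. Hence,
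$$
T'=a^{j-1}c\,\partial_x^{4j-3}+\cdots
$$
with $c\in K$, possibly zero. Comparing the coefficients of $\partial_x^{4j}$ in the two expressions for $\nabla T'$, we find
\begin{equation}\label{transport}
4ac_x-a_xc=f_ta+jfa_t.
\end{equation}

Regard $c$ as a rational function of $x$ over the algebraic closure of $F(t)$. The right-hand side of \eqref{transport} is a polynomial of degree at most $3$. Suppose that $c$ has a finite pole of order $\mu\Ge1$. If $a$ does not vanish there, the left-hand side has a pole of order $\mu+1$. If $a$ vanishes there, it has a pole of order $\mu$, because the roots of $a$ are simple and $4\mu+1\ne0$. So, $c$ is a polynomial. If its degree $\delta$ were at least $2$, the left-hand side would have degree $\delta+2$, because $4\delta-3\ne0$. Thus, $\deg c\Le1$.

Both $a$ and $a_t=-x(x-1)$ vanish at $x=0$ and $x=1$. By \eqref{transport}, so does $c$. Hence, $c=0$. Since $a$ and $a_t$ have different degrees, we obtain $f_t=0$ and $j=0$.

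We have shown that every nonzero element of $\ker\nabla$ has order $0$ and leading coefficient in $F$. The element $T-f\in\ker\nabla$ has negative order, so $T=f$.
\end{proof}

Since $HT=TH+\nabla T$ for $T\in R$, the ring $K[\Delta]$ is the skew polynomial ring $R[H]$. It is contained in $\widehat R[H]$. We denote the degree in $H$ by $\deg_H$. The ring $\widehat R[H]$ acts on $\widehat R$ by the $F$-linear maps
$$
\Big(\sum Q_iH^i\Big)*T=\sum Q_i\nabla^iT.
$$
In other words, $P*T$ is the remainder of $PT$ on right division by $H$. This makes $R$ a $K[\Delta]$-module isomorphic to $K[\Delta]/K[\Delta]H$. We let $\nabla$ and $*$ act on tuples componentwise.

\begin{lemma}\label{kernels}
We have:
\begin{enumerate}
\item\label{kernels1} If $P\in\widehat R[H]$ is nonzero, then its kernel on $\widehat R$ has dimension at most $\deg_HP$ over $F$.
\item\label{kernels2} The annihilator in $K[\Delta]$ of any $\mathbf T\in R^d$ contains a nonzero operator $P$ with $\deg_HP\Le d$. It also contains an operator that is monic in $H$.
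\end{enumerate}
\end{lemma}
\begin{proof}
Let $P*T=0$ with $T\ne0$. Then $PT=P'H$, where $\deg_HP'=\deg_HP-1$. The map $T'\mapsto\nabla(T^{-1}T')$ sends the kernel of $P$ to the kernel of $P'$. Its own kernel is $FT$ by Lemma~\ref{constants}. Statement~\eqref{kernels1} follows by induction.

The ring $R$ is a left principal ideal domain. So, the $d+1$ elements $\mathbf T,\nabla\mathbf T,\ldots,\nabla^d\mathbf T$ of $R^d$ are linearly dependent over $R$. Since $R^d$ is Noetherian, some $\nabla^i\mathbf T$ is an $R$-linear combination of the preceding ones. This proves statement~\eqref{kernels2}.
\end{proof}

The definition of $*$ and the proof of statement~\eqref{kernels2} remain valid over every $\Delta$-field containing $\Q(x,t)$.

\subsection{Darboux transformations and projective varieties}

Fix $n\Ge1$. For a matrix $C=(c_{jl})_{0\Le j,l\Le n}$ over $F$, we use the polynomials \eqref{psi} to define
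$$
\varphi_j(C)=\sum_{l=0}^nc_{jl}\psi_l,\qquad T_j(C)=\varphi_j(C)\,\partial_x-\varphi_j(C)_x\in R.
$$
The next lemma combines the operators $T_0(C),\ldots,T_n(C)$ into one without loss of information.

\begin{lemma}\label{cyclic}
There exist $g_0,\ldots,g_n\in\Q[x,t]$ and $Q_0,\ldots,Q_n\in\Q(x,t)[\Delta]$, computable from $n$, with the following properties:
\begin{enumerate}
\item\label{cyclic1} The Wronskian in $x$ of the $(n+1)^2$ functions $g_j\psi_l$, $0\Le j,l\Le n$, is nonzero.
\item\label{cyclic2} If $T(C)=\sum_jg_jT_j(C)$, then $Q_j*T(C)=T_j(C)$ for all $j$, $F$, and $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
By linearity, it suffices to let $C$ run over the matrix units. Let $\mathbf T_j$ be the resulting tuple of operators $T_j(C)$. Set
$$
E=\Q(x,t)\langle y_0,\ldots,y_n\rangle,\qquad\mathbf T=\sum_jy_j\mathbf T_j.
$$
By Lemma~\ref{kernels}\eqref{kernels2}, $P*\mathbf T=0$ for some nonzero $P\in E[\Delta]$.

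Fix $j$ and $b\in E$. Let $\varepsilon$ be the derivation of $E$ over $\Q(x,t)$ that commutes with $\Delta$, sends $y_j$ to $b$, and sends the other $y_i$ to $0$. Acting on coefficients, it gives a derivation of $E[\Delta]$ with $\varepsilon(H)=0$. Hence,
$$
0=\varepsilon(P*\mathbf T)=\varepsilon(P)*\mathbf T+(Pb)*\mathbf T_j.
$$
This shows that $P$ belongs to the left ideal
$$
\mathcal J=\{P'\in E[\Delta]\mid(P'b)*\mathbf T_j\in E[\Delta]*\mathbf T\ \text{ for all }b\in E\}.
$$
This ideal is also stable under right multiplication by $E$, and so under commutators with $x$ and $t$. A suitable iterated commutator takes $P$ to a nonzero element of $E$. Therefore, $1\in\mathcal J$, that is, $\mathbf T_j=Q_j*\mathbf T$ for some $Q_j\in E[\Delta]$.

The Wronskian of the $y_j\psi_l$ is a nonzero differential polynomial, since for $y_j=x^{(n+1)j}$ these functions have distinct degrees in $x$. Let $h$ be its product with a common denominator of the coefficients of the $Q_j$. By Lemma~\ref{density}, $h(g)\ne0$ for some $g\in\Q[x,t]^{n+1}$. Substituting $g$ for $y$ gives both properties. They can be checked for any candidate $(g_j,Q_j)$, so a suitable candidate is found by enumeration.
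\end{proof}

We fix these $g_j$. By property~\eqref{cyclic1}, the $g_j\psi_l$ are linearly independent over $F(t)$. The coefficient of $\partial_x$ in $T(C)$ is $\sum c_{jl}g_j\psi_l$, so the map $C\mapsto T(C)$ is injective.

Let $c\in F^{n+1}$ be a nonzero column. Then
$$
T(cc^{\top})=g\,(\psi\partial_x-\psi_x),\qquad g=\sum c_jg_j,\quad\psi=\sum c_l\psi_l.
$$
Both $T=T(cc^\top)$ and $H$ annihilate the function $\psi$. Hence, so does $\nabla T=HT-TH$. Dividing in $R$ by the first-order operator $T$, we find that $\nabla T=G_cT$ for some $G_c\in R$. By \eqref{nabla}, $\ord G_c\Le3$. The fourth-order operator
$$
B_c=H-G_c
$$
is a Darboux transform of $H$. It depends only on the point $[c]\in\PP^n(F)$, and $B_c*T=0$. Since $K[\Delta]=K[\Delta]B_c\oplus R$ and $R$ is a domain,
\begin{equation}\label{annihilator}
\{P\in K[\Delta]\mid P*T(cc^\top)=0\}=K[\Delta]B_c.
\end{equation}
By Lemma~\ref{kernels}\eqref{kernels1}, $B_c$ determines the line $FT$. Thus, distinct points give inequivalent operators.

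\begin{proposition}\label{common}
Let $\Lambda$ be an $F$-vector space of symmetric matrices of size $n+1$, and let
$$
I_\Lambda=\{P\in K[\Delta]\mid P*T(C)=0\ \text{ for all }C\in\Lambda\}.
$$
An operator $B\in K[\Delta]$ of positive order satisfies $I_\Lambda\subset K[\Delta]B$ if and only if it is equivalent to $B_c$ for a nonzero $c\in F^{n+1}$ with $cc^\top\in\Lambda$.
\end{proposition}
\begin{proof}
If $cc^\top\in\Lambda$, then $I_\Lambda\subset K[\Delta]B_c$ by \eqref{annihilator}.

Conversely, let $I_\Lambda\subset K[\Delta]B$ and $d=\dim\Lambda$. By Lemma~\ref{kernels}\eqref{kernels2}, some left multiple of $B$ is monic in $H$. So, the leading coefficient of $B$ in $H$ is a unit of $R$, and we may assume that $B$ is monic. Then $r=\deg_HB\Ge1$. By the same statement, $I_\Lambda$ contains a nonzero operator $AB$ with $\deg_HA\Le d-r$. The map $C\mapsto B*T(C)$ sends $\Lambda$ to the kernel of $A$. By Lemma~\ref{kernels}\eqref{kernels1}, there are linearly independent $C_1,\ldots,C_r\in\Lambda$ such that $B$ annihilates
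$$
\mathbf T=(T(C_1),\ldots,T(C_r))\in R^r.
$$
Since $B$ is monic of degree $r$,
\begin{equation}\label{span}
K[\Delta]*\mathbf T=R\,\mathbf T+R\,\nabla\mathbf T+\cdots+R\,\nabla^{r-1}\mathbf T.
\end{equation}

We now find the elements of order at most $1$ in this module, where the order of a tuple is the largest order of its entries. By \eqref{nabla},
$$
\nabla^i\mathbf T=v_i\,\partial_x^{3i+1}+\cdots,\qquad v_i\in K^r,\qquad v_{i+1}=-4a\,(v_i)_x+(3i+1)a_xv_i.
$$
The entries of $v_0$ are linearly independent over $F(t)$ by Lemma~\ref{cyclic}\eqref{cyclic1}, so their Wronskian in $x$ is nonzero. By the recursion, $v_0,\ldots,v_{r-1}$ are then linearly independent over $K$. Therefore, the leading terms cannot cancel in a sum $\sum_{i<r}A_i\nabla^i\mathbf T$ with $A_i\in R$. The order of this sum is
$$
\max\{\ord A_i+3i+1\mid A_i\ne0\}.
$$
Hence, the elements of order at most $1$ in \eqref{span} are those of $K\mathbf T$.

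By Lemma~\ref{cyclic}\eqref{cyclic2}, the tuple $Q_j*\mathbf T=(T_j(C_1),\ldots,T_j(C_r))$ is such an element. So, there are $h_0,\ldots,h_n\in K$ with
$$
T_j(C_i)=h_jT(C_i)\qquad\text{for all }i,j.
$$
Choose $p$ with $h_p\ne0$ and set $c_j=h_j/h_p$. Then $\varphi_p(C_i)\ne0$, and the equality $T_j(C_i)=c_jT_p(C_i)$ reads
$$
\varphi_j(C_i)=c_j\,\varphi_p(C_i),\qquad\varphi_j(C_i)_x=c_j\,\varphi_p(C_i)_x.
$$
It follows that $(c_j)_x=0$. Applying $H$ to the first equality, we then get $(c_j)_t=0$. Thus, $c=(c_0,\ldots,c_n)^\top\in F^{n+1}$, and the $j$th row of $C_i$ is $c_j$ times its $p$th row. Since $C_i$ is symmetric, it is a multiple of $cc^\top$. Therefore, $r=1$ and $cc^\top\in\Lambda$. By \eqref{annihilator}, $B=B_c$.
\end{proof}

\begin{theorem}\label{universality}
Let $X$ be a projective scheme over a field $F$. There exists a nonzero $L\in F(x,t)[\Delta]$ such that, for every field $F'\supset F$, the set $X(F')$ is in bijection with the set of equivalence classes of proper right factors of $L$ in $F'(x,t)[\Delta]$. The bijections are compatible with field extensions, and all these factors have order four. In particular,
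$$
L\ \text{is reducible over}\ F'(x,t)\quad\Longleftrightarrow\quad X(F')\ne\varnothing.
$$
If $F=\Q(s_1,\ldots,s_e)$, then $L$ can be computed from homogeneous equations of $X$.
\end{theorem}
\begin{proof}
After a Veronese embedding, $X\subset\PP^n$ is given by quadratic and linear forms. Squaring the linear forms does not change the points over any field. A quadratic form in $c$ is a linear form in $cc^\top$. So, there is a space $\Lambda$ of symmetric matrices over $F$ such that
\begin{equation}\label{rankone}
X(F')=\{[c]\in\PP^n(F')\mid cc^\top\in F'\otimes_F\Lambda\}
\end{equation}
for all $F'$. Let $d=\dim\Lambda$. The ideal $I_\Lambda$ is the kernel of a homomorphism
$$
K[\Delta]\to(K[\Delta]/K[\Delta]H)^d,
$$
and it is nonzero by Lemma~\ref{kernels}\eqref{kernels2}. Kernels commute with extension of scalars, so $I_\Lambda$ generates the ideal $I_{F'\otimes\Lambda}$ of $F'(x,t)[\Delta]$. Let $L\in I_\Lambda$ be given by Theorem~\ref{Bertini}. By Proposition~\ref{common}, applied over $F'$, the map $[c]\mapsto B_c$ is the required bijection. For $F=\Q(s_1,\ldots,s_e)$, each step of the construction is effective.
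\end{proof}

\begin{example}
Let $X$ be Selmer's cubic $3u^3+4v^3+5w^3=0$. We obtain an operator that is irreducible over $\Q(x,t)$ but reducible over $\mathbb R(x,t)$ and over $\Q_p(x,t)$ for every prime $p$.
\end{example}

\begin{remark}
Let $G$ be the group of solutions of $H$ in a differentially closed field. For each $C\ne0$, the operator $T(C)$ has a finite-dimensional kernel on $G$. So, the differential algebraic groups $T(C)G$, $0\ne C\in\Lambda$, are all isogenous to $G$ in the sense of \cite{CS}. The points of $X$ correspond to those of them that are defined by one operator. This property is not preserved by isogenies, so the quotients of a Jordan--H\"older series do not record it.
\end{remark}

\section{Main result}\label{mainsection}

We will apply Theorem~\ref{universality} to a field $F$ of rational functions in the remaining variables. The usual forms of Hilbert's tenth problem over such fields concern affine varieties, and a projective closure may have new rational points at infinity. So, we first prove the projective statement that we need.

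\subsection{Preparation}

Let the field $k$ and the integer $e$ be as in one of the following cases:
\begin{enumerate}
\item[(a)] $k=\Q$ and $e=1$;
\item[(b)] $k$ is algebraically closed or real closed, and $e=2$;
\item[(c)] $k$ is arbitrary, and $e=6$.
\end{enumerate}
Set $F_0=\Q(s_1,\ldots,s_e)$ and $F=k(s_1,\ldots,s_e)$.

\begin{definition}
Let $Z$ be a projective $F_0$-scheme. A subset of $Z(F)$ is called \emph{projectively Diophantine} if it is the image of $Y(F)$ under a morphism $Y\to Z$ of projective $F_0$-schemes.
\end{definition}

Disjoint unions and fibre products show that these sets are closed under finite unions, intersections, and products, and under images and preimages by morphisms of projective $F_0$-schemes. We will also use the Weil restriction $\Res$ along a finite extension of $F_0$. It takes projective schemes to projective schemes, since it becomes a product of conjugates after a finite base change \cite[Section~7.6]{BLR}.

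Let $\E$ be the elliptic curve
$$
v^2=u^3+u+1
$$
over $\Q$. Its $j$-invariant $6912/31$ is not an integer, so its only endomorphisms over any field are the integers. Let $F_0'=\Q(\E^e)$, and let $p_i=(u_i,v_i)\in\E(F_0')$ be the $i$th projection. The group of signed permutations of $p_1,\ldots,p_e$ acts faithfully on $F_0'$. Its fixed field is generated by the elementary symmetric functions of $u_1,\ldots,u_e$, which we identify with $s_1,\ldots,s_e$. Thus, $F_0'$ is a Galois extension of $F_0$, and
$$
F'=F\otimes_{F_0}F_0'=k(\E^e).
$$
The Galois group acts by $F_0$-automorphisms on the abelian variety $Z=\Res_{F_0'/F_0}\E$. A rational map $\E^e\to\E$ is the sum of a constant and a homomorphism. Hence,
\begin{equation}\label{MW}
Z(F)=\E(F')=\E(k)\oplus\Z p_1\oplus\cdots\oplus\Z p_e.
\end{equation}
Note that the $p_i$ belong to $Z(F_0)$.

\begin{lemma}\label{multiplication}
The following sets are projectively Diophantine:
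$$
\Z p_1\subset Z(F),\qquad\Pi=\{(\alpha p_1,\beta p_1,\alpha\beta p_1)\mid\alpha,\beta\in\Z\}\subset Z^3(F).
$$
\end{lemma}
\begin{proof}
Let $\iota$ be the element of the Galois group that changes the sign of $p_1$. By \eqref{MW}, the image of $1-\iota$ on $Z(F)$ is $2\Z p_1$. The set $\Z p_1$ is the union of this image and its translate by $p_1$. It remains to express the equality $\gamma=\alpha\beta$ as a projectively Diophantine condition on $(\alpha p_1,\beta p_1,\gamma p_1)$, where $\alpha,\beta,\gamma\in\Z$.

\medskip
\emph{Case} (a). We follow \cite{Denef}, making sure that no variable takes the value $\infty$. Write $s=s_1=u_1$. The odd function $\tau=u/v$ is a local parameter at the origin of $\E$. Hence, for every $\alpha\in\Z$, the element
$$
z_\alpha=\tau(\alpha p_1)/\tau(p_1)
$$
belongs to $F=\Q(s)$ and takes the value $\alpha$ at $s=\infty$. The set of pairs $(\alpha p_1,z_\alpha)$ is projectively Diophantine in $(Z\times\PP^1)(F)$. Indeed, $\tau/\tau(p_1)$ induces a morphism $Z\to\Res_{F_0'/F_0}\PP^1$, and we take its fibre product with the natural embedding of $\PP^1$.

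The group $\E(\Q)$ is infinite by the Nagell--Lutz theorem, since twice the point $(0,1)$ has $u=1/4$. It is finitely generated, so there is a point $p_0\in\E(\Q)\setminus2\E(\Q)$. Since $\E(F)=\E(\Q)$, the set
$$
\mathcal C=u(p_0+2\E(\Q))\subset\PP^1(F)
$$
is projectively Diophantine. It is contained in $\Q$, because the coset does not contain the origin. It is unbounded above, because the coset is dense in the circle $\E(\mathbb R)$.

Let $f=z_\alpha z_\beta-z_\gamma$. We claim that $\gamma=\alpha\beta$ if and only if there are $c\in\mathcal C$ and $(w_0:\cdots:w_5)\in\PP^5(F)$ such that
\begin{equation}\label{squares}
\big(1+(c-s)f^2\big)w_0^2=w_1^2+\cdots+w_5^2.
\end{equation}
Suppose that \eqref{squares} holds. Then $w_0\ne0$, since $F$ is formally real. So, $1+(c-s)f^2\Ge0$ for large real $s$, which forces $f(\infty)=\alpha\beta-\gamma=0$. Conversely, let $f(\infty)=0$. Choose a positive $c\in\mathcal C$ such that $sf^2\Le1$ for all real $s\Ge c$. Then $1+(c-s)f^2$ is nonnegative wherever it is defined on $\mathbb R$. By Pourchet's theorem \cite{Pourchet}, every such element of $\Q(s)$ is a sum of five squares. This proves the claim.

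Homogenizing \eqref{squares} in each of $z_\alpha,z_\beta,z_\gamma,c$ gives a closed subscheme of $(\PP^1)^4\times\PP^5$. These four coordinates are always finite, so no new solutions appear. Thus, $\Pi$ is projectively Diophantine.

\medskip
\emph{Cases} (b) \emph{and} (c). Write $e=2\ell$. For $\ell=1$, the argument is a version of the one in \cite{KR,Eisentraeger}. Set
$$
q_i=\alpha p_i+p_{\ell+i},\qquad q_{\ell+i}=\gamma p_i+\beta p_{\ell+i},\qquad1\Le i\Le\ell.
$$
Since the Galois group permutes the $p_i$ transitively, $q=(q_1,\ldots,q_e)$ is the image of $(\alpha p_1,\beta p_1,\gamma p_1)$ under a fixed $F_0$-morphism $Z^3\to Z^e$.

Let $W\subset\E^e\times\PP^{2^e-1}$ be the closed subscheme over $\Q$ whose fibre over $q$ is the quadric of the Pfister form
\begin{equation}\label{Pfister}
\langle1,-v(q_1)\rangle\otimes\cdots\otimes\langle1,-v(q_e)\rangle.
\end{equation}
Here each factor is homogenized in $v(q_i)\in\PP^1$, so that it becomes $\langle0,-1\rangle$ if $v(q_i)=\infty$. Let $F''=F'\otimes_\Q\Q(\sqrt{-1})$. The set of $q\in Z^e(F)$ whose fibre has an $F''$-point is projectively Diophantine, as one sees by applying the Weil restriction from $F_0'(\sqrt{-1})$ to the projection $W\to\E^e$. So, it suffices to show that the quadric \eqref{Pfister} has an $F''$-point if and only if $\gamma=\alpha\beta$.

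Let $\gamma\ne\alpha\beta$. Then $q\colon\E^e\to\E^e$ is an isogeny, so it is surjective and \'etale. The function $v$ has a simple zero on $\E$ over $\bar k$. Hence, the functions $t_i=v(q_i)$ form a system of local parameters at some $\bar k$-point of $\E^e$. This gives a homomorphism
$$
F''\to\bar k(\E^e)\subset\bar k((t_1))\cdots((t_e)).
$$
The last field has a valuation with group $\Z^e$, and the values of the $2^e$ coefficients of \eqref{Pfister} are distinct modulo $2\Z^e$. Therefore, the form is anisotropic.

Let $\gamma=\alpha\beta$, so that $q_{\ell+i}=\beta q_i$. If $\beta=0$, then the form has a zero coefficient and is isotropic. Otherwise, its coefficients are nonzero elements of the field $\Q(q_1,\ldots,q_\ell)$, which has transcendence degree $\ell$. In case~(b), the ring $k(q_1)\otimes_\Q\Q(\sqrt{-1})$ is a function field of one variable over an algebraically closed field, or a product of two such fields. The form has dimension four, so it is isotropic by Tsen's theorem.

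In case~(c), the field $\Q(q_1,q_2,q_3)(\sqrt{-1})\subset F''$ has cohomological $2$-dimension at most $2+3=5$ \cite[Sections~II.4.2 and~II.4.4]{Serre}. So, its group $H^6(-,\Z/2)$ is zero. By \cite{Voevodsky}, this group is isomorphic to $K_6^M/2$, which maps onto the quotient $I^6/I^7$ of powers of the fundamental ideal of the Witt ring \cite{Milnor}. Thus, the form \eqref{Pfister} belongs to $I^7$. An anisotropic nonzero form in $I^7$ has dimension at least $2^7$ \cite{ArasonPfister}. Our form has dimension $2^6$, so it is isotropic.
\end{proof}

\begin{proposition}\label{projective}
There is an algorithm that assigns to a polynomial $\Psi$ with integer coefficients a projective $F_0$-scheme $X_\Psi$, given by homogeneous equations, such that $X_\Psi(F)\ne\varnothing$ if and only if $\Psi$ has an integer zero.
\end{proposition}
\begin{proof}
With additional unknowns, the equation $\Psi=0$ becomes a system of equations of the forms $\alpha=1$, $\alpha+\beta=\gamma$, and $\alpha\beta=\gamma$. Represent an integer $\alpha$ by $\alpha p_1\in Z(F)$. Equations of the first two forms are closed conditions on powers of $Z$. For membership in $\Z p_1$ and in $\Pi$, fix once and for all two morphisms as in Lemma~\ref{multiplication}. Let $X_\Psi$ be the fibre product that imposes all these conditions. Its equations in a Segre embedding are computed from the system and this fixed finite set of data.
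\end{proof}

\subsection{Main result}

\begin{theorem}\label{main}
Let $k$ be a field of characteristic zero. Suppose that one of the following holds:
\begin{enumerate}
\item[\rm(a)] $k=\Q$ and $m\Ge3$;
\item[\rm(b)] $k$ is algebraically closed or real closed, and $m\Ge4$;
\item[\rm(c)] $m\Ge8$.
\end{enumerate}
Then, from a polynomial $\Psi$ with integer coefficients, one can compute an operator $L_\Psi$ with coefficients in $\Z[x_1,\ldots,x_m]$ such that
$$
L_\Psi\ \text{is reducible in}\ \D_m(k)\quad\Longleftrightarrow\quad\Psi\ \text{has an integer zero}.
$$
Consequently, no algorithm decides whether an operator with coefficients in $\Z[x_1,\ldots,x_m]$ is reducible in $\D_m(k)$.
\end{theorem}
\begin{proof}
Let $e$ be $1$, $2$, or $6$, respectively. Set $x=x_1$, $t=x_2$, and $s_i=x_{i+2}$ for $1\Le i\Le e$. Let $L_\Psi\in F_0(x,t)[\Delta]$ be the operator that Theorem~\ref{universality} assigns to the scheme $X_\Psi$ of Proposition~\ref{projective}. After multiplying it on the left by a nonzero polynomial, we may assume that its coefficients lie in $\Z[x_1,\ldots,x_m]$.

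For each $i$, the degree in $\partial_i$ is additive on products in $\D_m(k)$. So, no factor of $L_\Psi$ involves $\partial_3,\ldots,\partial_m$. Hence, $L_\Psi$ is reducible in $\D_m(k)$ if and only if it is reducible in $F_1(x,t)[\Delta]$, where $F_1=k(x_3,\ldots,x_m)$. By Theorem~\ref{universality}, this means that $X_\Psi(F_1)\ne\varnothing$. The field $F_1$ is purely transcendental over the infinite field $F$. By specialization, $X_\Psi(F_1)\ne\varnothing$ if and only if $X_\Psi(F)\ne\varnothing$. The first statement now follows from Proposition~\ref{projective}.

By the theorem of Davis, Putnam, Robinson, and Matiyasevich \cite{Matiyasevich}, no algorithm decides whether $\Psi$ has an integer zero. This gives the second statement.
\end{proof}

\begin{corollary}\label{nobound}
Let $k$ be algebraically closed and $m\Ge4$. There is no computable function $b$ on $\D_m(\Q)$ with the following property: if $L$ is reducible in $\D_m(k)$, then $L=AB$ for operators $A,B\in\D_m(k)$ of positive order whose coefficients have numerators and denominators of degree at most $b(L)$.
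\end{corollary}
\begin{proof}
The existence of a factorization within a given degree bound is a first-order statement about $k$ with rational parameters. Such statements are decidable. So, a function $b$ would contradict Theorem~\ref{main}.
\end{proof}

\begin{remark}
The requirement that the factors have rational coefficients is essential. Reducibility over a differentially closed extension of the coefficient field is decidable by quantifier elimination.
\end{remark}

\subsection{Operators in two variables}

\begin{corollary}\label{twovariables}
From a polynomial $\Psi$ with integer coefficients, one can compute an operator that is reducible in $\D_2(\Q)$ if and only if $\Psi$ has a rational zero.
\end{corollary}
\begin{proof}
By Theorem~\ref{universality}, it suffices to construct a projective scheme over $\Q$ that has a rational point if and only if $\Psi$ has a rational zero. That this is possible is due to R.~Robinson (see \cite{Poonen}). Let $\Psi^h(z,u_1,\ldots,u_n)$ be the homogenization of $\Psi$, and consider the system
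$$
\Psi^h(z,u)=0,\qquad v^2-2w^2=z^2,\qquad\sum_{i=1}^nu_i^2+\sum_{j=1}^4r_j^2=v^2.
$$
In a rational solution with $z=0$, we have $v=w=0$, and then all coordinates vanish. So, a nonzero solution gives a zero of $\Psi$. Conversely, let $u$ be a rational zero of $\Psi$. Take $z=1$ and a solution of Pell's equation with $v^2\Ge\sum u_i^2$. The $r_j$ exist by the four-square theorem.
\end{proof}

\section{Factors of a prescribed order}\label{prescribed}

One can also ask whether an operator has a right factor of a given order. Here the factors of other orders need not be excluded, and one derivation is enough. The construction below carries the idea of \cite{Reineke} over to differential modules.

\begin{proposition}\label{orderfive}
Let $X$ be a projective scheme over $F_0=\Q(s_1,\ldots,s_e)$. One can compute $L\in F_0(x)[\partial_x]$ such that, for every field $F\supset F_0$, the operator $L$ has a right factor of order five in $F(x)[\partial_x]$ if and only if $X(F)\ne\varnothing$.
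\end{proposition}
\begin{proof}
Describe $X$ by a space $\Lambda$ as in \eqref{rankone}, and keep the same letter after extending scalars to $F$. For $i=2,3$, let $M_i$ be the differential module of $\partial_x^i-x$. Thus, $M_i=F(x)^i$, and $\partial_x$ acts by $v\mapsto v_x+A_iv$ for a polynomial matrix $A_i$. The only slope of $M_i$ at infinity is $(i+1)/i$, so $M_i$ is irreducible over $\overline F(x)$ \cite[Chapter~3]{vdPS}. Its endomorphism ring is therefore $F$. Hence, for a finite-dimensional $F$-space $V$, the submodules of $M_i\otimes_FV$ are the $M_i\otimes_FV'$ with $V'\subset V$.

Fix a nonzero rational $3\times2$ matrix $J$, and write $C^{(j)}$ for the $j$th column of a matrix $C$. Make
$$
M=(M_3\otimes_FF^{n+1})\oplus(M_2\otimes_F\Lambda)
$$
a differential module by letting the first summand be a submodule and setting
$$
\partial_x(v\otimes C)=(v_x+A_2v)\otimes C+\sum_{j=0}^n\frac{Jv}{x-j}\otimes C^{(j)}.
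$$
If $c\ne0$ and $cc^\top\in\Lambda$, then $(M_3\otimes c)\oplus(M_2\otimes cc^\top)$ is a submodule of dimension five.

Conversely, let $N\subset M$ be a submodule of dimension five. Its composition factors are one copy of $M_2$ and one copy of $M_3$. So, $N$ meets the first summand in $M_3\otimes c$ and projects onto $M_2\otimes C$, for some nonzero $c\in F^{n+1}$ and $C\in\Lambda$. Let $\lambda$ be a linear form on $F^{n+1}$ with $\lambda(c)=0$. Applying $\lambda$ to the first summand turns $N$ into the graph of an $F(x)$-linear map $Y\colon M_2\to M_3$. Since $N$ is a submodule,
$$
Y_x+A_3Y-YA_2=-\sum_{j=0}^n\frac{\lambda(C^{(j)})}{x-j}\,J.
$$
At a finite point, the left-hand side is either regular or has a pole of order at least two. Hence, $\lambda(C^{(j)})=0$ for all $j$. So, all columns of $C$ are multiples of $c$. Since $C$ is symmetric, it is a multiple of $cc^\top$, and $[c]\in X(F)$.

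The module $M$ is defined over $F_0(x)$. Let $L$ be the minimal operator of a cyclic vector of its dual over this field \cite[Chapter~2]{vdPS}. The monic right factors of $L$ of order five correspond to the five-dimensional quotients of the dual, that is, to the five-dimensional submodules of $M$.
\end{proof}

\begin{theorem}
No algorithm decides whether an operator in $\D_m(\Q)$ has a right factor of order five in $\D_m(k)$ in any of the following cases: $k=\Q$ and $m\Ge2$; $k$ is algebraically closed or real closed and $m\Ge3$; $k$ is arbitrary and $m\Ge7$.
\end{theorem}
\begin{proof}
Set $x=x_1$ and $s_i=x_{i+1}$, and apply Proposition~\ref{orderfive} to the scheme $X_\Psi$ of Proposition~\ref{projective}. As in the proof of Theorem~\ref{main}, the factors of the resulting operator involve only $\partial_1$. So, it has a right factor of order five if and only if $X_\Psi$ has a point over $k(x_2,\ldots,x_m)$. This holds if and only if $\Psi$ has an integer zero.
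\end{proof}

\end{document}
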